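# Optimal Entropy Contraction and Hypercontractivity in the Quantization of the Sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Berezin–Toeplitz quantization of the sphere at spin $j$, as well as the Husimi map, contracts entropy by the optimal factor $j/(j+1)$, for any number of spins. This strengthens the Berezin–Lieb inequalities and places the pressure of every quantum pair Hamiltonian within a factor $(j+1)/j$ of the pressure of one classical model. We also show that the sharp Sobolev, logarithmic Sobolev and hypercontractive inequalities of the sphere hold for matrices at every spin, with unchanged constants. Optimal hypercontractivity extends to arbitrarily many spins in an explicit range of exponents. For $\mathbb{CP}^{d-1}$ we determine the logarithmic Sobolev constant up to an absolute factor.

## 1 Introduction

This paper is concerned with how much information is lost in passing between functions on a phase space and their quantizations. The Berezin–Lieb inequalities [2, 3, 4] say that convex functionals decrease in both directions, but not by how much. Aschieri, Ruba and Solovej [1] obtained sharp linear estimates for this passage on $\mathbb{CP}^{d-1}$, in terms of derivatives of the symbol. We prove sharp nonlinear estimates on $\mathbb{CP}^1=\mathbb S^2$. Their constants do not depend on the number of copies of the system, so they apply to quantum spin systems in the thermodynamic limit.

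Let $m\ge1$, and let $|z\rangle\in\mathrm{Sym}^m(\mathbb C^d)$ be the coherent state at $z\in\mathbb{CP}^{d-1}$. The quantization and Husimi maps are
$$\mathrm{Op}_m[f]=\dim \mathrm{Sym}^m(\mathbb C^d)\int f(z)\,|z\rangle\langle z|\,dz,\qquad \mathrm H_m[T](z)=\langle z|T|z\rangle ,$$
where $dz$ has total mass one. We write $\tau$ both for the normalized trace and for the integral. For operators and functions alike we put
$$\|A\|_p=\tau(|A|^p)^{1/p},\qquad \mathrm{Ent}(\rho)=\tau(\rho\log\rho)-\tau(\rho)\log\tau(\rho)\quad(\rho\ge0).$$
Unless stated otherwise, $d=2$, so that $j=m/2$ is the spin. For a system of $N$ spins with levels $m_1,\dots,m_N$ we set
$$\mathrm{Op}=\bigotimes_i\mathrm{Op}_{m_i},\qquad \mathrm H=\bigotimes_i\mathrm H_{m_i},\qquad \kappa=\max_i\frac{m_i}{m_i+2}.$$

**Theorem 1.** *For every positive operator $\rho$ and every integrable $f\ge0$ on $(\mathbb S^2)^N$,*
$$\mathrm{Ent}(\mathrm H[\rho])\le\kappa\,\mathrm{Ent}(\rho),\qquad \mathrm{Ent}(\mathrm{Op}[f])\le\kappa\,\mathrm{Ent}(f).\tag{1.1}$$
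*For every self-adjoint $T$ and every bounded real $h$,*
$$\kappa\log\int e^{\mathrm H[T]/\kappa}\le\log\tau(e^{T}),\qquad \log\tau(e^{\mathrm{Op}[h]})\le\frac1\kappa\log\int e^{\kappa h}.\tag{1.2}$$
*In each of these inequalities the constant $\kappa$ is optimal.*

The Berezin–Lieb inequalities give (1.1) and (1.2) with $1$ in place of $\kappa$. To see what is gained, consider $N$ spins $S_1,\dots,S_N$ of magnitude $j$ with arbitrary real couplings, and the corresponding classical function of unit vectors:
$$T=\sum_{i<k}\sum_{a,b=1}^3K_{ik}^{ab}S_i^aS_k^b,\qquad h=\sum_{i<k}\sum_{a,b=1}^3K_{ik}^{ab}\omega_i^a\omega_k^b .$$
The sign of the Hamiltonian and the temperature are absorbed in $K$. Let $P_{\rm q}=\log\tau(e^T)$ and $P_{\rm cl}(\lambda)=\log\int e^{\lambda h}$. Lieb's bounds [3] involve two different classical models: $P_{\rm cl}(j^2)\le P_{\rm q}\le P_{\rm cl}((j+1)^2)$. Theorem 1 improves both bounds and makes the two models coincide.

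**Corollary 2.** *For all $j$, $N$ and $K$,*
$$\frac{j}{j+1}\,P_{\rm cl}\big(j(j+1)\big)\ \le\ P_{\rm q}\ \le\ \frac{j+1}{j}\,P_{\rm cl}\big(j(j+1)\big).$$

Thus, for any sequence of such models and at any spin, the quantum pressure per site tends to zero exactly when that of classical spins of length $\sqrt{j(j+1)}$ does.

We turn to the heat semigroup. Let $\mathcal L$ be the Casimir operator, normalized to have eigenvalues $l(l+d-1)$. In the conventions of [1], it is $-\frac14\Delta$ on functions and $\frac12\mathcal Q$ on operators. For $d=2$ we have $\mathcal LA=\sum_a[S^a,[S^a,A]]$. We write $\mathcal E(A)=\tau(A^*\mathcal LA)$.

**Theorem 3.** *Let $A$ be an operator on $\mathrm{Sym}^m(\mathbb C^2)$. For $1\le p<\infty$, $p\neq2$,*
$$\frac{\|A\|_p^2-\|A\|_2^2}{p-2}\le\frac12\,\mathcal E(A),\qquad\text{and}\qquad \mathrm{Ent}(|A|^2)\le\mathcal E(A).\tag{1.3}$$
*The constants are optimal. For $1<p<q<\infty$, the map $e^{-t\mathcal L}$ is a contraction from $L^p$ to $L^q$ if and only if*
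$$e^{-4t}\le\frac{p-1}{q-1}.\tag{1.4}$$

For several spins, $\mathcal L$ denotes the sum of the single-site operators.

**Theorem 4.** *Consider $N$ spins, and let $1<p\le2\le q<\infty$ and $p'=p/(p-1)$.*

1) *Each of $\mathrm{Op}$ and $\mathrm H$ is a contraction from $L^p$ to $L^q$ if and only if $\frac{p-1}{q-1}\ge\kappa$.*
2) *Let $m=\min_im_i$ and $q_*=\min\{4,\,2+9/m\}$. Suppose that $p'$ and $q$ belong to $\{2\}\cup[q_*,\infty)$. Then $e^{-t\mathcal L}$ is a contraction from $L^p$ to $L^q$ if and only if* (1.4) *holds.*
3) *The best constant $c$ in $\mathrm{Ent}(|A|^2)\le c\,\mathcal E(A)$ satisfies $1\le c\le\frac{q_*\log(q_*-1)}{2(q_*-2)}$. The upper bound is at most $\log3$, and it is $1+O(m^{-2})$.*

In higher dimensions the spectral gap no longer determines the constant, but we can identify its order.

**Theorem 5.** *Let $d\ge2$. The best constant $c$ in $\mathrm{Ent}(|A|^2)\le c\,\mathcal E(A)$ on $\mathrm{Sym}^m(\mathbb C^d)^{\otimes N}$ satisfies, for all $m$ and $N$,*
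$$\frac{1}{2d}\log\Big(2+\frac dm\Big)\le c\le\frac{12}{d}\log\Big(2+\frac dm\Big).$$

Let us relate these results to earlier work. Hypercontractivity and logarithmic Sobolev inequalities go back to Nelson [5] and Gross [6]. To our knowledge, the optimal constants for the semigroup $e^{-t\mathcal L}$ were known only at the two ends of the scale of spins. For functions on the sphere, formally $m=\infty$, Theorem 3 is due to Mueller and Weissler [7], Bidaut-Véron and Véron [8], and Beckner [9]. For $m=1$ the semigroup is the qubit depolarizing semigroup, whose tensor powers were treated in [10, 11]. For general $m$, transference from the group gives estimates that are uniform in $m$ but not sharp [12, 13]. The recent tensorization theorems for qudits [14, 15] concern the depolarizing semigroup, which differs from $e^{-t\mathcal L}$ when $m\ge2$. We have not found Theorem 1 in the literature for any $m\ge2$.

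Our proofs pass through all intermediate spins, using the channels of Lieb and Solovej [16]. The reduction to diagonal operators uses a majorization proved for the spin-raising channel by Abreu [17]. It follows the bosonic result [18], and a similar reduction for bosonic logarithmic Sobolev inequalities appears in [19]. The resulting commutative problem is a Pólya urn, whose spectrum is classical [20]. The main new step is a nonlinear maximum principle for this problem. Maximum principles for entropy optimizers were used in [21] to derive bounds from curvature. Ours compares two adjacent increments of an optimizer, and this yields the exact constant.

Three questions are left open. We do not treat the exponents in $(2,q_*)$ in part 2) of Theorem 4, nor exponents on the same side of $2$ in part 1). We also do not find exact constants for $d\ge3$.

The paper is organized as follows. Section 2 reduces problems about adjacent spins to problems about step functions. Section 3 proves Theorem 1 and Corollary 2, and Section 4 proves Theorem 3. Section 5 deals with tensor products and proves Theorems 4 and 5. Two elementary inequalities are deferred to Appendix A.

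## 2 Preparations

### 2.1 Quantization maps and norms

We use the following facts from [1, Sections 2–4]. The maps $\mathrm{Op}_m$ and $\mathrm H_m$ are completely positive, unital and $\tau$-preserving, and they are adjoint to each other. They do not increase $\mathrm{Ent}$ or any $L^p$ norm. There are decompositions into pairwise inequivalent irreducible representations
$$L^2(\mathbb{CP}^{d-1})=\bigoplus_{l\ge0}\mathcal H_{l,l},\qquad \mathrm{End}(\mathrm{Sym}^m(\mathbb C^d))=\bigoplus_{l=0}^m\mathcal H_{l,l},$$
and $\mathcal L=l(l+d-1)$ on $\mathcal H_{l,l}$. For $l\le m$, both $\mathrm{Op}_m\mathrm H_m$ and $\mathrm H_m\mathrm{Op}_m$ act on $\mathcal H_{l,l}$ as the scalar
$$b_{m,l}=\binom ml\Big/\binom{m+d-1+l}{l},\tag{2.1}$$
and we put $b_{m,l}=0$ for $l>m$. For $d=2$, with $n=m+1$ and $L=l(l+1)/2$,
$$b_{m,l}=\prod_{i=1}^l\frac{n-i}{n+i}\le b_{m,1}^{\,L}\quad(l\le m),\qquad b_{m,1}=\frac m{m+2}.\tag{2.2}$$
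The inequality holds because $\operatorname{artanh}(i/n)\ge i\operatorname{artanh}(1/n)$.

If $X$ is bounded and self-adjoint with $\tau(X)=0$, then up to $O(\epsilon^3)$,
$$\mathrm{Ent}(1+\epsilon X)=\log\tau(e^{\epsilon X})=\tfrac{\epsilon^2}2\|X\|_2^2,\qquad \|1+\epsilon X\|_p^2=1+(p-1)\epsilon^2\|X\|_2^2 .$$
Take $X\in\mathcal H_{1,1}$ at a single site, chosen with the largest $m_i$. This proves the optimality and "only if" statements in Theorems 1, 3 and 4, and the bound $c\ge1$ in Theorem 4. It also gives $c\ge2/d$ in Theorem 5. We will not return to these points.

Two standard observations allow us to work with positive elements.

**Lemma 6.** 1) *The $L^p\to L^q$ norm of a completely positive map $\Phi$ can be computed on positive inputs* [22].

2) *We have $\mathcal E(|A|)+\mathcal E(|A^*|)\le2\,\mathcal E(A)$* [23].

*Proof.* 1) Apply $\Phi$ to the entries of the positive matrix $\begin{pmatrix}|A^*|&A\\A^*&|A|\end{pmatrix}$. Hölder's inequality then gives $\|\Phi A\|_q^2\le\|\Phi|A|\|_q\,\|\Phi|A^*|\|_q$.

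2) The form $\mathcal E$ is a sum of terms $\|[X,\cdot\,]\|_2^2$ with $X$ self-adjoint. For self-adjoint $B$, computing in its eigenbasis shows that $\|[Y,|B|]\|_2\le\|[Y,B]\|_2$. Take $B=\begin{pmatrix}0&A\\A^*&0\end{pmatrix}$ and $Y=X\oplus X$. ∎

### 2.2 Adjacent spins and majorization

Let $W$ be the inclusion of $\mathrm{Sym}^{m+1}(\mathbb C^2)$ into $\mathrm{Sym}^m(\mathbb C^2)\otimes\mathbb C^2$, and define
$$\mathrm C_m[T]=W^*(T\otimes1)W .$$
This map is completely positive, unital and equivariant. By Schur's lemma its adjoint $\mathrm C_m^*$ is also unital, so both maps preserve $\tau$. Coherent states are tensor powers, and therefore
$$\mathrm H_m=\mathrm H_{m+1}\mathrm C_m,\qquad \mathrm{Op}_m=\mathrm C_m^*\mathrm{Op}_{m+1}.\tag{2.3}$$
It follows that $\mathrm C_m^*\mathrm C_m=b_{m,l}/b_{m+1,l}$ on $\mathcal H_{l,l}$. By (2.1) this means
$$\mathrm C_m^*\mathrm C_m=1-\frac{\mathcal L}{n(n+1)},\qquad n=m+1.\tag{2.4}$$

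Now let $\{\nu,\nu'\}=\{n,n+1\}$ with $n\ge2$, and let $\varepsilon=\nu'-\nu=\pm1$. Divide $[0,1]$ into $\nu$ equal intervals, called *cells*, and identify $x\in\mathbb R^\nu$ with the step function equal to $x_k$ on the $k$th cell. Let $\mathsf Ex$ be obtained by averaging $x$ over each of the $\nu'$ equal intervals of $[0,1]$. Throughout, "decreasing" is meant in the weak sense.

**Lemma 7.** *Let $\Phi:M_\nu\to M_{\nu'}$ be positive, unital and $\tau$-preserving. Let $A$ be self-adjoint, with decreasing eigenvalue vector $x$. Then $\tau(\varphi(\Phi A))\le\int_0^1\varphi(\mathsf Ex)$ for every convex $\varphi$.*

*Proof.* If $P\in M_{\nu'}$ is a projection of rank $k$, then $0\le\Phi^*P\le1$ and $\tau(\Phi^*P)=k/\nu'$. Hence
$$\tau(P\,\Phi A)\le\int_0^{k/\nu'}x=\int_0^{k/\nu'}\mathsf Ex,$$
with equality for $k=\nu'$. So the eigenvalues of $\Phi A$ are majorized by $\mathsf Ex$, and Karamata's inequality applies. ∎

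We may apply the lemma to $\mathsf E$ itself, acting on the diagonal of a matrix. It shows that rearranging $x$ decreasingly cannot lower $\int\varphi(\mathsf Ex)$.

For $1\le k\le\nu-1$, the point $k/\nu$ lies inside one of the $\nu'$ intervals, and that interval contains no other such point. It extends a distance $\theta_k/\nu'$ to the left of $k/\nu$ and $(1-\theta_k)/\nu'$ to the right, where
$$\theta_k=\tfrac12+\varepsilon\big(\tfrac k\nu-\tfrac12\big).$$
On this interval $\mathsf Ex$ equals
$$y_k=\theta_kx_k+(1-\theta_k)x_{k+1}.$$
On any remaining interval $\mathsf Ex=x$. Put $G_k=k(\nu-k)$, so that $G_0=G_\nu=0$. Then
$$\theta_k(1-\theta_k)=\frac{G_k}{\nu^2},\qquad G_k=\frac{G_{k+1}+G_{k-1}}2+1,\qquad 1-2\theta_k=\varepsilon\,\frac{G_{k+1}-G_{k-1}}{2\nu}.\tag{2.5}$$
Terms multiplied by $G_0$ or $G_\nu$ are understood to be absent.

Both of our maximum principles end with the same observation. For decreasing $x$, call $k\in\{1,\dots,\nu-1\}$ *active* if $x_k>x_{k+1}$.

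**Lemma 8.** *Suppose that $x$ is decreasing and not constant, and that every active $k$ points to at least one active neighbour $k\pm1$. Then two adjacent active indices point to each other.*

*Proof.* The largest active index points to the left. Let $k+1$ be the smallest active index that does so. Then $k$ is active and does not point to the left, so it points to $k+1$. ∎

## 3 Entropy contraction

Changing the dimension by one always costs a definite fraction of the entropy.

**Proposition 9.** *Let $\{\nu,\nu'\}=\{n,n+1\}$ with $n\ge2$. Every positive, unital, $\tau$-preserving map $\Phi:M_\nu\to M_{\nu'}$ satisfies*
$$\mathrm{Ent}(\Phi\rho)\le\Big(1-\frac2{n(n+1)}\Big)\mathrm{Ent}(\rho),\qquad\rho\ge0.$$

*Proof.* Fix $\eta$ with $1-\frac2{n(n+1)}<\eta<1$. By Lemma 7 and homogeneity, it is enough to show that
$$F(x)=\mathrm{Ent}(\mathsf Ex)-\eta\,\mathrm{Ent}(x)\le0$$
for $x\ge0$ of mean one. The functional $F$ has a decreasing maximizer $x$ on this simplex. We show that $x$ is constant.

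*Step 1: $x$ is strictly positive.* Otherwise let $x_k$, $k\ge2$, be the first vanishing entry. Let $w$ be the fraction of the $k$th cell on which $\mathsf Ex=0$. Since $y_{k-1}>0$,
$$1-w\ge\frac\nu{\nu'}(1-\theta_{k-1})\ge\frac1{n+1}\ge\frac2{n(n+1)}>1-\eta .$$
Replace $x$ by $(1-t)x+t\nu\mathbb 1_{\text{cell }k}$. This changes $F$ by $(w-\eta)\,t\log t+O(t)$, which is positive for small $t$. This is a contradiction.

*Step 2: the Euler–Lagrange equation.* Define
$$\xi_k=\log\frac{x_k}{x_{k+1}},\qquad \alpha_k=\frac1{\theta_k}\log\frac{y_k}{x_{k+1}},\qquad \beta_k=\frac1{1-\theta_k}\log\frac{x_k}{y_k},\qquad \delta_k=\alpha_k-\beta_k .$$
Then $\xi_k=\theta_k\alpha_k+(1-\theta_k)\beta_k$. Concavity of the logarithm gives $0\le\beta_k\le\xi_k\le\alpha_k$. These numbers are positive when $k$ is active, and zero otherwise.

Stationarity of $F$ says that the average of $\log\mathsf Ex$ over the $k$th cell equals $\eta\log x_k$ plus a constant. Subtracting $\log x_k$ and using (2.5), we get
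$$\frac{G_{k-1}\alpha_{k-1}-G_k\beta_k}{n(n+1)}=-(1-\eta)\log x_k+\text{const},\qquad1\le k\le\nu .$$
Subtract the equation for $k$ from that for $k+1$. For active $k$ this gives
$$G_k(\alpha_k+\beta_k)-G_{k+1}\beta_{k+1}-G_{k-1}\alpha_{k-1}=n(n+1)(1-\eta)\,\xi_k<2\xi_k .$$
We have $\alpha_k+\beta_k-2\xi_k=(1-2\theta_k)\delta_k$. With the last two identities in (2.5), the inequality becomes
$$G_{k+1}\big(\alpha_k-\gamma\delta_k-\beta_{k+1}\big)+G_{k-1}\big(\beta_k+\gamma\delta_k-\alpha_{k-1}\big)<0,\tag{3.1}$$
where $\gamma=\frac12(1-\frac\varepsilon\nu)$. Since $\nu\ge3$ when $\varepsilon=-1$, we have $0<\gamma\le\frac23$.

Say that $k$ points to $k+1$ if the first term in (3.1) is negative, and to $k-1$ if the second one is. The numbers $\alpha_k-\gamma\delta_k$ and $\beta_k+\gamma\delta_k$ are positive, so only active indices can be pointed to. If $x$ is not constant, Lemma 8 gives active $k$ and $k+1$ with
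$$\beta_{k+1}>\alpha_k-\gamma\delta_k,\qquad\alpha_k>\beta_{k+1}+\gamma\delta_{k+1}.$$
In particular,
$$\beta_{k+1}>\alpha_k-\tfrac23\delta_k\qquad\text{and}\qquad\delta_{k+1}<\delta_k.\tag{3.2}$$

*Step 3: (3.2) is impossible.* For fixed $\theta$, regard $\alpha$ and $\beta$ as functions of $\xi\ge0$. Explicitly,
$$\alpha=\theta^{-1}\log(1-\theta+\theta e^\xi),\qquad\beta=\frac{\xi-\theta\alpha}{1-\theta}.$$
Differentiating gives $d\alpha/d\beta=e^\xi$, which lies between $e^\beta$ and $e^\alpha$. Integrating from $\xi=0$, we obtain $\alpha\ge e^\beta-1$ and $\beta\ge1-e^{-\alpha}$. With $\phi(s)=e^s-1-s$, this reads
$$\phi(\beta)\le\alpha-\beta\le\phi(-\alpha),\tag{3.3}$$
whatever the value of $\theta$.

Let $\beta_*>0$ solve $\phi(\beta_*)=\phi(-\alpha_k)$. By (3.2), (3.3) and Lemma A1,
$$\beta_{k+1}>\alpha_k-\tfrac23\phi(-\alpha_k)\ge\beta_* .$$
Using (3.3) twice more,
$$\delta_{k+1}\ge\phi(\beta_{k+1})>\phi(\beta_*)=\phi(-\alpha_k)\ge\delta_k,$$
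which contradicts (3.2). Hence $x$ is constant and $\max F=0$. ∎

*Proof of Theorem 1.* First let $N=1$. By (2.4) and Proposition 9, both $\mathrm C_k$ and $\mathrm C_k^*$ contract entropy by the factor $b_{k,1}/b_{k+1,1}$. For $M>m$, (2.3) gives
$$\mathrm H_m=\mathrm H_M\mathrm C_{M-1}\cdots\mathrm C_m,\qquad\mathrm{Op}_m=\mathrm C_m^*\cdots\mathrm C_{M-1}^*\mathrm{Op}_M .$$
Since $\mathrm H_M$ and $\mathrm{Op}_M$ do not increase entropy, $\mathrm H_m$ and $\mathrm{Op}_m$ contract it by the factor $b_{m,1}/b_{M,1}$. Letting $M\to\infty$ proves (1.1).

We proceed by induction on $N$, using a standard chain rule argument. Write $D(\rho\|\sigma)=\tau(\rho\log\rho-\rho\log\sigma)$. This quantity does not increase under $\tau$-preserving completely positive maps [24]. If $\rho_1$ is the normalized partial trace of $\rho$ over the last $N-1$ sites, then
$$\mathrm{Ent}(\rho)=\mathrm{Ent}(\rho_1)+D(\rho\|\rho_1\otimes1).$$
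When the first site is classical, the last term equals $\int\mathrm{Ent}(\rho(z))\,dz$.

Let $\mathrm H'$ and $\mathrm{Op}'$ be the maps on the last $N-1$ sites, and put $\sigma=(\mathrm H_{m_1}\otimes\mathrm{id})\rho$. Then
$$\begin{aligned}\mathrm{Ent}(\mathrm H[\rho])&=\mathrm{Ent}(\mathrm H_{m_1}[\rho_1])+\int\mathrm{Ent}(\mathrm H'[\sigma(z)])\,dz\\&\le\kappa\,\mathrm{Ent}(\rho_1)+\kappa D(\sigma\|\sigma_1\otimes1)\\&\le\kappa\,\mathrm{Ent}(\rho_1)+\kappa D(\rho\|\rho_1\otimes1)=\kappa\,\mathrm{Ent}(\rho).\end{aligned}$$
Similarly, with $g=(\mathrm{id}\otimes\mathrm{Op}')f$,
$$\begin{aligned}\mathrm{Ent}(\mathrm{Op}[f])&\le\mathrm{Ent}(\mathrm{Op}_{m_1}[f_1])+D(g\|f_1\otimes1)\\&\le\kappa\,\mathrm{Ent}(f_1)+\kappa\int\mathrm{Ent}(f(z,\cdot))\,dz=\kappa\,\mathrm{Ent}(f).\end{aligned}$$

Finally, the Gibbs variational principle states that $\log\tau(e^T)$ is the supremum of $\tau(T\rho)-\mathrm{Ent}(\rho)$ over $\rho\ge0$ with $\tau(\rho)=1$. For such $\rho$, and for every probability density $f$, we get from (1.1)
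$$\int f\,\mathrm H[T]-\kappa\,\mathrm{Ent}(f)\le\tau(T\,\mathrm{Op}[f])-\mathrm{Ent}(\mathrm{Op}[f])\le\log\tau(e^T),$$
$$\tau(\rho\,\mathrm{Op}[h])-\mathrm{Ent}(\rho)\le\int h\,\mathrm H[\rho]-\tfrac1\kappa\mathrm{Ent}(\mathrm H[\rho])\le\tfrac1\kappa\log\int e^{\kappa h}.$$
Taking suprema gives (1.2). ∎

*Proof of Corollary 2.* We have $\mathrm H_m[S^a]=j\omega^a$ and $S^a=\mathrm{Op}_m[(j+1)\omega^a]$, see [3]. Hence $\mathrm H[T]=j^2h$ and $T=\mathrm{Op}[(j+1)^2h]$. Apply (1.2) with $\kappa=j/(j+1)$. ∎

## 4 Sobolev inequalities for one spin

In this section $\nu=n=m+1$ and $\nu'=n+1$. For $x\in\mathbb R^n$, adding up the variances of $x$ on the $n+1$ intervals gives
$$e(x):=n(n+1)\big(\|x\|_2^2-\|\mathsf Ex\|_2^2\big)=\frac1n\sum_{k=1}^{n-1}G_k(x_k-x_{k+1})^2 .$$
By Lemma 7, decreasing rearrangement does not increase $e$. If $A$ is self-adjoint with decreasing eigenvalue vector $x$, then (2.4) and Lemma 7 give an inequality of Pólya–Szegő type:
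$$\mathcal E(A)=n(n+1)\big(\|A\|_2^2-\|\mathrm C_mA\|_2^2\big)\ge e(x).\tag{4.1}$$

*Proof of Theorem 3.* We prove the first inequality in (1.3) for $p>1$, $p\ne2$. The case $p=1$ and the second inequality follow by letting $p\to1$ and $p\to2$. By Lemma 6 and (4.1), it is enough to show that the minimum of
$$e(x)+\frac2{p-2}\|x\|_2^2\qquad\text{over }x\ge0,\quad\|x\|_p=1,$$
is attained at the constant vector.

Let $x$ be a decreasing minimizer. It is strictly positive. Indeed, raising its first vanishing entry by $t$ would lower $e$ by a positive multiple of $t$, while changing both norms by $o(t)$. With $w=p-1$ and $u_k=x_k-x_{k+1}$, the Euler–Lagrange equation is
$$G_ku_k-G_{k-1}u_{k-1}+\frac2{w-1}x_k=\lambda x_k^w .$$
Divide by $x_k^w$, and eliminate $\lambda$ by subtracting the next equation. Put $s_k=\frac12u_k(x_k^{-w}+x_{k+1}^{-w})$. Using (2.5), we obtain
$$G_{k+1}\big(s_k-x_{k+1}^{-w}u_{k+1}\big)+G_{k-1}\big(s_k-x_k^{-w}u_{k-1}\big)=2\int_{x_{k+1}}^{x_k}r^{-w}\,dr-2s_k .$$
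For active $k$ the right side is negative, because the trapezoid rule overestimates the integral of a strictly convex function.

Say that $k$ points to $k+1$ if the first term on the left is negative, and to $k-1$ if the second one is. Since $s_k>0$, only active indices can be pointed to. If $x$ is not constant, Lemma 8 gives active $k$ and $k+1$ that point to each other. In terms of $X=x_k/x_{k+1}>1$ and $Z=x_{k+2}/x_{k+1}<1$, this means
$$1-Z>(X-1)\,\frac{1+X^{-w}}2,\qquad X-1>(1-Z)\,\frac{1+Z^{-w}}2.\tag{4.2}$$

Let $\sigma=\tanh(\frac w2\log X)$, so that $\frac12(1+X^{-w})=\frac1{1+\sigma}$. Multiplying the two inequalities in (4.2) gives $Z^{-w}<1+2\sigma$. On the other hand, the first inequality and the convexity of $\operatorname{artanh}$ on $[0,1)$ give
$$\log Z^{-w}\ge w(1-Z)>\frac{w\log X}{1+\sigma}=\frac{2\operatorname{artanh}\sigma}{1+\sigma}\ge2\operatorname{artanh}\frac\sigma{1+\sigma}=\log(1+2\sigma).$$
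This contradiction proves (1.3).

Hypercontractivity follows by Gross's argument [6, 25]. By Lemma 6 and continuity we may take $A>0$. Put $A_t=e^{-t\mathcal L}A$ and $r=r(t)=1+(p-1)e^{4t}$. Then
$$\frac d{dt}\log\|A_t\|_r=\|A_t\|_r^{-r}\Big(\frac{4(r-1)}{r^2}\,\mathrm{Ent}(A_t^r)-\tau(A_t^{r-1}\mathcal LA_t)\Big).$$
In an eigenbasis of $A_t$, the scalar inequality
$$(a-b)(a^{r-1}-b^{r-1})\ge\frac{4(r-1)}{r^2}\,(a^{r/2}-b^{r/2})^2$$
gives $\tau(A_t^{r-1}\mathcal LA_t)\ge\frac{4(r-1)}{r^2}\mathcal E(A_t^{r/2})$. By (1.3), the derivative is therefore nonpositive. ∎

Applying (1.3) to $1+A/p$ and letting $p\to\infty$ also yields Onofri's inequality at every spin. For self-adjoint $A$,
$$\log\tau(e^A)\le\tau(A)+\tfrac14\mathcal E(A).$$

## 5 Tensor products

For matrices, hypercontractive bounds do not pass to tensor products by Minkowski's inequality, as they do for functions. We will factor the maps of interest through maps with classical inputs, where an argument of King [26] is available.

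**Lemma 10.** *Let $\Theta_1,\dots,\Theta_N$ be positive maps from functions on probability spaces to matrices. If each is a contraction from $L^p$ to $L^q$, then so is their tensor product.*

*Proof.* We first recall King's inequality: for positive matrices $R_k$ and $B_k$,
$$\Big\|\sum_kR_k\otimes B_k\Big\|_q\le\Big\|\sum_k\|B_k\|_q\,R_k\Big\|_q.\tag{5.1}$$
By rescaling we may assume $\|B_k\|_q=1$. Let $V=(R_1^{1/2},R_2^{1/2},\dots)$ and $B=\bigoplus_k1\otimes B_k$. The sum on the left is $(V\otimes1)B(V^*\otimes1)$. Normalize the trace of the second factor. The Lieb–Thirring inequality $\mathrm{Tr}(Y^{1/2}XY^{1/2})^q\le\mathrm{Tr}\,X^qY^q$, valid for $X,Y\ge0$ [27], bounds the trace of the $q$th power of this sum by
$$\mathrm{Tr}\big[((V^*V)^q\otimes1)B^q\big]=\mathrm{Tr}(V^*V)^q=\mathrm{Tr}\Big(\sum_kR_k\Big)^q .$$
This proves (5.1).

Let $\Theta'=\Theta_2\otimes\dots\otimes\Theta_N$, which is a contraction by induction. Positive maps with commutative domain are completely positive. By Lemma 6 and density, it is thus enough to consider $f=\sum_k\mathbb 1_{\Omega_k}\otimes f_k$ with disjoint $\Omega_k$ and $f_k\ge0$. By (5.1),
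$$\|(\Theta_1\otimes\Theta')f\|_q\le\Big\|\Theta_1\Big[\sum_k\|\Theta'f_k\|_q\mathbb 1_{\Omega_k}\Big]\Big\|_q\le\Big\|\sum_k\|f_k\|_p\mathbb 1_{\Omega_k}\Big\|_p=\|f\|_p .\qquad∎$$

The next lemma is standard, and holds for all $d$ and $N$.

**Lemma 11.** *If $q>2$ and $\|e^{-t\mathcal L}\|_{2\to q}\le1$, then $\mathrm{Ent}(|A|^2)\le\frac{2q}{q-2}\,t\,\mathcal E(A)$.*

*Proof.* Stein interpolation for the family $e^{-\zeta t\mathcal L}$, $0\le\operatorname{Re}\zeta\le1$, gives $\|e^{-st\mathcal L}A\|_{q_s}\le\|A\|_2$ for $0\le s\le1$, where $\frac1{q_s}=\frac{1-s}2+\frac sq$. For $A>0$, differentiating at $s=0$ gives $(\frac12-\frac1q)\mathrm{Ent}(A^2)\le t\,\mathcal E(A)$. Lemma 6 covers general $A$. ∎

*Proof of Theorem 4.* 1) By duality and Lemma 10, it is enough to treat a single map $\mathrm{Op}_m$ with $b_{m,1}\le\frac{p-1}{q-1}$. Choose $s,t\ge0$ with $e^{-4s}=p-1$ and $e^{4t}=q-1$, and write
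$$\mathrm{Op}_m=e^{-t\mathcal L}\,\Gamma\,e^{-s\mathcal L}.$$
By (2.2), the norm of $\Gamma$ on $\mathcal H_{l,l}$ is
$$b_{m,l}^{1/2}\,e^{2(s+t)L}\le\Big(b_{m,1}\,\frac{q-1}{p-1}\Big)^{L/2}\le1 .$$
So $\Gamma$ is a contraction between the $L^2$ spaces. The factor $e^{-s\mathcal L}$ is a contraction from $L^p(\mathbb S^2)$ to $L^2(\mathbb S^2)$, by the theorem of Mueller and Weissler [7]. The factor $e^{-t\mathcal L}$ is a contraction from $L^2$ to $L^q$, by Theorem 3.

2) By duality and the semigroup property, we may assume that $p=2$, $q\ge q_*$ and $e^{4t}=q-1$. Consider one site. Let $m$ now denote its level, and write $b_l=b_{m,l}$. Then $q\ge\min\{4,2+9/m\}$, and Lemma A2 shows that $a=(q-1)b_1-1\ge0$. Define
$$\Theta=\mathrm{Op}_m\big(1+\tfrac a2\mathcal L\big)^{-1/2}.$$
The second factor is an average of heat operators on $\mathbb S^2$, so $\Theta$ is positive. On $\mathcal H_{l,l}$ it is $\mu_l^{1/2}$ times an isometry, where $\mu_l=b_l/(1+aL)$. We claim that for $l\le m$,
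$$(q-1)^{-L}\le\mu_l\le\frac1{1+(q-2)L}.\tag{5.2}$$
The lower bound is Lemma A2. For the upper bound, (2.2), Bernoulli's inequality and $L^2\ge L$ give
$$\mu_l^{-1}\ge\big(1+(b_1^{-1}-1)L\big)(1+aL)\ge1+\big(b_1^{-1}(1+a)-1\big)L=1+(q-2)L .$$

By (1.3) and the upper bound in (5.2),
$$\|\Theta f\|_q^2\le\|\Theta f\|_2^2+\tfrac{q-2}2\,\mathcal E(\Theta f)\le\|f\|_2^2 .$$
By the lower bound, $e^{-t\mathcal L}=\Theta\Gamma$, where $\Gamma$ is an $L^2$ contraction from matrices to functions. Now take the tensor product over all sites. The product of the maps $\Gamma$ is a contraction of Hilbert spaces, and the product of the maps $\Theta$ is a contraction from $L^2$ to $L^q$ by Lemma 10.

3) Apply Lemma 11 with $q=q_*$ and $t=\frac14\log(q_*-1)$. The resulting constant equals $\operatorname{artanh}(u)/u$, where $u=1-2/q_*\le\min\{\frac12,\frac9{2m}\}$. ∎

*Proof of Theorem 5.* Put $\Lambda=\log(2+d/m)$. From (2.1) and the bounds $(k/l)^l\le\binom kl\le(ek/l)^l$, we get $b_{m,l}\ge e^{-(1+\Lambda)l}$ for $l\le m$. With $t_0=(1+\Lambda)/(2d)$ it follows that
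$$e^{-2t_0l(l+d-1)}\le b_{m,l}.$$
Hence for every $s\ge0$ we can write
$$e^{-(s+t_0)\mathcal L}=\mathrm{Op}\;e^{-s\mathcal L}\,\Gamma,$$
where $\Gamma$ is an $L^2$ contraction from operators to functions on $(\mathbb{CP}^{d-1})^N$.

This manifold has Ricci curvature $2d$. The Bakry–Émery theorem [28] states that if $\mathrm{Ric}\ge R>0$, then $\|e^{\sigma\Delta}\|_{2\to q}\le1$ whenever $e^{2R\sigma}\ge q-1$. So on functions, $e^{-s\mathcal L}=e^{s\Delta/4}$ is a contraction from $L^2$ to $L^4$ for $s=(\log3)/d$. Since $\mathrm{Op}$ is a contraction on $L^4$, Lemma 11 gives
$$c\le4(s+t_0)=\frac{4\log3+2+2\Lambda}d\le\frac{12\Lambda}d .$$

For the lower bound we work at one site. There $\mathcal E(A)=\frac12\sum_{i,k}\|[E_{i,k},A]\|_2^2$, where the $E_{i,k}$ represent the matrix units. Let $P$ be the spectral projection onto $\{E_{1,1}\ge1\}$. Then $\tau(P)=\frac m{m+d-1}$, and
$$\mathcal E(P)=\sum_{k\ge2}\|E_{1,k}(1-P)\|_2^2=m\,\tau(1-P)=(d-1)\,\tau(P).$$
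Since $\mathrm{Ent}(P)=-\tau(P)\log\tau(P)$, we obtain $dc\ge\log(1+\frac{d-1}m)$. We also know that $dc\ge2$. Therefore
$$\Lambda\le\log3+\log\Big(1+\frac{d-1}m\Big)\le2dc .\qquad∎$$

## A Two elementary inequalities

The first lemma is a form of Alzer's inequality between the geometric, identric and logarithmic means [29].

**Lemma A1.** *Let $\phi(s)=e^s-1-s$. If $\alpha,\beta>0$ and $\phi(\beta)=\phi(-\alpha)$, then $\alpha-\beta\ge\frac23\phi(-\alpha)$.*

*Proof.* Put $\sigma=\frac12(\alpha+\beta)$. The hypothesis reads $e^\beta-e^{-\alpha}=2\sigma$, so
$$e^\beta=\frac{\sigma e^\sigma}{\sinh\sigma},\qquad e^{-\alpha}=\frac{\sigma e^{-\sigma}}{\sinh\sigma}.$$
With $\ell=\log(\sinh\sigma/\sigma)$, we find $\alpha-\beta=2\ell$ and $\phi(-\alpha)=\sigma\coth\sigma-1+\ell$. The claim is thus that
$$g(\sigma)=2\ell-\sigma\coth\sigma+1\ge0 .$$
This holds because $g(0+)=0$ and
$$\sigma\sinh^2\!\sigma\;g'(\sigma)=\sigma\sinh\sigma\cosh\sigma+\sigma^2-2\sinh^2\sigma=\sum_{k\ge2}\frac{2^{2k-2}(2k-4)}{(2k)!}\,\sigma^{2k}\ge0 .\qquad∎$$

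**Lemma A2.** *Let $d=2$, $b_l=b_{m,l}$ and $q\ge\min\{4,2+9/m\}$. Then $a=(q-1)b_1-1\ge0$, and*
$$(q-1)^Lb_l\ge1+aL\qquad\text{for }0\le l\le m,\quad L=l(l+1)/2 .$$

*Proof.* That $a\ge0$ is immediate from $b_1=m/(m+2)$. For $l=0,1$ there is equality, so let $l\ge2$. Then $L\ge3$, and the claim is equivalent to
$$\psi(a):=L\log(1+a)-\log(1+aL)\ \ge\ \log\frac{b_1^L}{b_l}.$$
We have
$$\psi'(a)=\frac{L(L-1)\,a}{(1+a)(1+aL)}\ge0,\tag{A1}$$
so it suffices to consider the two cases below.

*The case $q=4$.* For $l=2$,
$$\frac{1+3a}{b_2}=\frac{(7m-4)(m+3)}{m(m-1)}\le27 ,$$
because $5m^2-11m+3\ge0$ for $m\ge2$. For $l\ge3$, use $a\le2$ and $b_l\ge b_{l,l}$ to get
$$\frac{1+aL}{b_l}\le(1+2L)\binom{2l+1}l .$$
At $l=3$ the right side is $455\le3^6$. When $l$ increases by one, it grows by a factor at most $8$, while $3^L$ grows by the factor $3^{l+1}$.

*The case $q=2+9/m$ with $m\ge5$.* Here $n=m+1\ge6$ and $a=\frac7{n+1}\ge\frac6n$. Integrate (A1) up to $6/n$ and use $L\le n(n-1)/2$. This gives
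$$\psi(a)\ge\frac{L(L-1)(6/n)^2}{2\cdot2\cdot3n}\ge\frac{2L^2}{n^3}.$$
On the other hand, summing the inequality $(i(i+1))^{k+1}-(i(i-1))^{k+1}\ge(2k+2)\,i^{2k+1}$ shows that $\sum_{i\le l}i^{2k+1}\le(2L)^{k+1}/(2k+2)$. Since $2L\le n^2$, (2.2) gives
$$\log\frac{b_1^L}{b_l}\le2\sum_{i=1}^l\Big(\operatorname{artanh}\frac in-\frac in\Big)\le\frac{4L^2}{n^3}\sum_{k\ge1}\frac1{(2k+1)(k+1)}=(2\log2-1)\frac{4L^2}{n^3}<\frac{2L^2}{n^3}.\qquad∎$$
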